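\documentclass[12pt]{article}
\usepackage{amssymb,mathrsfs,amsmath}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{\it Remark}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\def\pp{\mathbb{P}}\def\ee{\mathbb{E}}\def\dd{{\rm d}}
\def\NR{\mathbb{R}}\def\NN{\mathbb{N}}\def\NT{\mathbb{T}}\def\GG{\mathbb{G}}
\def\cQ{{\cal Q}}\def\cL{{\cal L}}\def\cF{{\cal F}}\def\cR{{\cal R}}
\def\cD{{\cal D}}\def\cI{{\cal I}}\def\cG{{\cal G}}\def\cE{{\cal E}}
\def\sA{\mathsf{A}}\def\sX{\mathsf{X}}\def\sV{\mathsf{V}}\def\sg{\mathsf{g}}
\def\eps{\varepsilon}\def\ind{{\bf 1}}
\def\qed{\hfill\rule{6pt}{6pt}\bigskip}

\begin{document}
\title{On the Markov field property\\ of solutions to singular stochastic heat equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
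\maketitle

\begin{abstract}
We consider subcritical heat equations driven by space-time white noise whose solutions are defined by renormalisation in a regularity structure. We show that the solution and its noise together form a germ Markov field in space-time. On the torus this covers generalised KPZ systems and the two-dimensional Yang--Mills Langevin dynamic, conditioned not to blow up. For the dynamical $\Phi^4_3$ model, on the torus and on $\NR^3$, the solution alone is a Markov field. This holds for every mass and for every open set, bounded or not, which keeps away from the initial time. The proof makes no comparison with the linear equation. It derives the Markov property from a causal interior estimate for the difference of two solutions, by a criterion which also allows degenerate and non-Gaussian noise.
\end{abstract}

\noindent{\large KEY WORDS}\hspace{0.4cm}
singular stochastic partial differential equation, Markov random field, regularity structures, dynamical $\Phi^4_3$ model

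\section{Introduction}
A stochastic partial differential equation (SPDE) turns independent random inputs into a field $u$ by a local rule. One therefore expects the parts of $u$ inside and outside a region of space-time to be independent once $u$ is known infinitesimally near the boundary. This is the germ Markov property, see \cite{McK63,Roz82}. It goes well beyond the Markov property in time, because information crosses a lateral boundary in both directions. It gives a meaning to the description of an SPDE as a field theory with a local action, and it is the first step in studying a solution along a spatial direction.

For linear equations the property is well understood. The Gaussian case is governed by the criteria of Pitt \cite{Pit71} and K\"unsch \cite{Kun79}, see also \cite{BK08}, and non-Gaussian noise was treated by Kusuoka \cite{Kus79} and Iwata \cite{Iwa92}. For the linear heat equation on the line, Assing and Bichard \cite{AB13} proved the finer statement that $(u,\partial_xu)$ is a strong Markov process in $x$.

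For nonlinear equations the basic result is due to Nualart and Pardoux \cite{NP94}, who treated the Cauchy problem for $\partial_tu=\partial_x^2u+f(u)+\xi$. They also showed that the time-periodic solution is Markov only in the linear case, and elliptic equations behave similarly \cite{DMN94}. So locality alone is not enough. The positive result of \cite{NP94}, the extension proposed in \cite{AB13}, and the corresponding result for diffusions on graphs \cite{LRW21} all remove the interaction by Girsanov's theorem.

This route is closed for singular SPDEs such as the dynamical $\Phi^4_3$ model
\begin{equation}\label{phi4}
\partial_tu=\Delta u-u^3+(\mu+\infty)u+\xi ,\qquad x\in\NR^3 .
\end{equation}
Even on a torus, the law of the solution is singular with respect to that of the linear equation \cite{HKN24}. Approximation does not help directly, since conditional independence is not preserved by limits in probability. The closest result we know is the Markov property of the $\Phi^4_3$ \emph{measure} on a cylinder, proved by Barashkov and Gunaratnam \cite{BG25}. It concerns the field at one fixed time and uses its Gibbsian form.

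Our first main result, Theorem \ref{main}, states that $(u,\xi)$ is a space-time Markov field for a general class of equations solved in regularity structures \cite{Hai14}. It requires neither reversibility, nor non-degeneracy of the noise, nor global existence. The second, Theorem \ref{phi4theo}, states that the solution of (\ref{phi4}) is a Markov field on its own. It holds in infinite volume, for every $\mu$, and also for unbounded regions. This gives a Markov property along each spatial direction.

Three limitations should be stated. The regions must keep away from the initial time, where the law of the field is arbitrary. We do not identify the germ $\sigma$-algebra with Cauchy data, as \cite{AB13} would suggest. Among singular equations, we pass from $(u,\xi)$ to $u$ only for (\ref{phi4}).

The key idea is to view the inside and the outside as two parties with independent inputs who communicate through a collar around the boundary. If they spoke in turns, their inputs would remain independent given the transcript; this is the rectangle property of communication protocols \cite{KN97}. Here they speak simultaneously and continuously. We therefore observe the transcript through an auxiliary noise, and let each party estimate its own current message by simulating the other party. Parabolic smoothing controls the error by the \emph{past} of the auxiliary noise. If that noise grows quickly in time, the error is negligible in total variation, even along an unbounded boundary.

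Section \ref{notation} fixes the notation. Section \ref{results} states the results along the steps of the method:
\begin{itemize}
\item bound the conditional dependence created by a causal exchange (Lemma \ref{split});
\item deduce the Markov property from an interior estimate (Theorem \ref{criterion});
\item prove this estimate in a regularity structure (Proposition \ref{interior}, Theorem \ref{main});
\item represent renormalised solutions by local models (Proposition \ref{bphz});
\item recover the noise locally from the solution (Proposition \ref{cube}, Theorem \ref{phi4theo}).
\end{itemize}
All proofs are in Section \ref{proofs}.

\section{Notation}\label{notation}
Let $M$ be $\NT^d=\NR^d/\mathbb{Z}^d$ or $\NR^d$, let $T<\infty$ be arbitrary, and put $\cQ=(0,T)\times M$ and $\cL=\partial_t-\Delta$. Fields may be vector valued. For $z=(s,x)$ we write $|z|$ for the maximum norm and $\|z\|=|s|^{1/2}\vee|x|$. We set $\langle x\rangle=1+|x|$ on $\NR^d$ and $\langle x\rangle=1$ on $\NT^d$. We use the boxes
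$$B(z,\rho)=\{y:|y-z|<\rho\},\qquad B_t(z,\rho)=B(z,\rho)\cap((-\infty,t)\times M),$$
and, for a distribution $w$, the weak norms
$$[w]_{N,O}=\sup\{|w(\varphi)|:\varphi\in C_c^\infty(O),\ \|\varphi\|_{C^N}\le1\}.$$

An \emph{input} is a pair $\omega=(\iota,\xi)$. The noise $\xi$ is an independently scattered random measure on $\cQ$, for example Gaussian or L\'evy white noise. The random element $\iota$ is independent of $\xi$. It contains the initial datum and, where needed, the noise outside $\cQ$. Random objects are measurable functions of $\omega$, and a superscript, as in $u'$, indicates that they are computed from another input $\omega'$ with the same law. A field is \emph{adapted} if, for every $t$, its restriction to times before $t$ is a function of $\iota$ and of the noise before $t$.

For open $O\subseteq\cQ$, let $\cF^u(O)$ be generated by $u(\varphi)$, $\varphi\in C_c^\infty(O)$, and let $\cF(O)=\cF^u(O)\vee\sigma(\xi|_O)$. All $\sigma$-algebras are completed. For $A\subseteq\cQ$, let $A^\eps$ be its open $\eps$-neighbourhood in $\cQ$ and put, as in \cite{Roz82},
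$$germ(A)=\bigcap_{\eps>0}\cF(A^\eps),\qquad germ^u(A)=\bigcap_{\eps>0}\cF^u(A^\eps).$$
We call $(u,\xi)$ a \emph{Markov field} if, for every $t_0\in(0,T)$ and every open $D\subseteq(t_0,T)\times M$, the $\sigma$-algebras $germ(D)$ and $germ(\cQ\setminus D)$ are conditionally independent given $germ(\partial D)$. The boundary is taken relative to $\cQ$. We call $u$ a Markov field if the same holds with $germ^u$.

A \emph{truncation} is a kernel $K$ with compact support in $\{t\ge0\}$ which is smooth off the origin, equals the heat kernel near the origin, and annihilates polynomials up to a fixed, sufficiently large degree. Then $\cL K=\delta_0+\tilde K$ with $\tilde K$ smooth, so that
\begin{equation}\label{param}
w=K*\cL w-\tilde K*w .
\end{equation}
Parabolic rescaling gives truncations with arbitrarily small support.

We use regularity structures as in \cite{Hai14,BHZ19}. They are cut off at a large degree, are finite dimensional, contain the polynomials, and carry an integration map $\cI$ of order two. We write $|\tau|_\alpha$ for the norm of the component of degree $\alpha$, and $Q_\gamma$ for the projection onto degrees below $\gamma$. Models $Z=(\Pi,\Gamma)$ are admissible for some truncation $K$. The norm of $\cD^\gamma(O)$ is
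$$\|U\|_{\gamma,O}=\sup_{y\in O}|U(y)|\ \vee\ \max_{\alpha<\gamma}\ \sup_{\substack{y,y'\in O\\0<\|y-y'\|\le1}}\frac{|U(y)-\Gamma_{yy'}U(y')|_\alpha}{\|y-y'\|^{\gamma-\alpha}} .$$
We need the reconstruction and Schauder theorems in their local, non-anticipative form \cite[Thms.\ 3.10, 5.12, Prop.\ 7.2 and proof of Thm.\ 7.1]{Hai14}. Let $\gamma>0$ and $O=B_t(z,\rho)$ with $\rho\le1/2$, and let $\Lambda\ge1$ bound the norm of $Z$ on $B(z,3)$. There are $C,p,r$, independent of $z,t,Z$, with the following properties.
\begin{itemize}
\item[(R)] For $U\in\cD^\gamma(O)$, the distribution $\cR U$ on $O$ depends only on the restrictions of $U$ and $Z$ to $O$, and $[\cR U]_{r,O}\le C\Lambda^p\|U\|_{\gamma,O}$. If $\varphi^\ell_y$ is the parabolic rescaling of a fixed test function to scale $\ell\le1$ around $y\in O$, and is supported in $O$, then
$$|(\cR U-\Pi_yU(y))(\varphi_y^\ell)|\le C\Lambda^p\ell^\gamma\|U\|_{\gamma,O}.$$
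\item[(S)] Let $\gamma+2\notin\NN$. Let $G\in\cD^\gamma((-\infty,t)\times M)$ take values in the domain of $\cI$ and vanish outside $O$. Then there is ${\cal K}G\in\cD^{\gamma+2}(O)$, with norm at most $C\Lambda^p$ times that of $G$, such that ${\cal K}G-\cI G$ is polynomial valued and $\cR{\cal K}G=K*\cR G$.
\end{itemize}

\section{Results}\label{results}
We start with the probabilistic step, which involves no equation. Let $\omega=(\omega_0,\omega_1,\omega_2)$ have independent components. Think of $\omega_0$ as public and of $\omega_i$ as the private input of party $i$. With independent copies $\tilde\omega_1,\tilde\omega_2$, put
$$\omega^1=(\omega_0,\omega_1,\tilde\omega_2),\qquad\omega^2=(\omega_0,\tilde\omega_1,\omega_2).$$
Let $\Omega_0\subseteq\Omega_*$ be measurable sets of values of $\omega$ with $\pp(\Omega_*)>0$, and write $\pp_*=\pp(\,\cdot\,|\,\Omega_*)$. Later, $\Omega_*$ will be the event that there is no blow-up.

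Let $H=H_1\oplus H_2$ be a separable Hilbert space with projections $\pi_i$. The transcript is a random element $Y=Y(\omega)$ of $C([0,T];H)$ which is bounded on $\Omega_0$ and zero off $\Omega_*$. Finally, let $\sA(s)$ be operators on $H$, continuous in $s$ for the Hilbert--Schmidt norm, and put
$$|y|_t^2=\int_0^t\Big\|\int_0^s\sA(s-s')y(s')\,\dd s'\Big\|^2\dd s .$$

\begin{lemma}\label{split}
Let $T\int_0^T\|\sA(s)\|_{HS}^2\,\dd s\le a^2$ with $a\in(0,1]$. Assume that there are $C_0,\delta>0$ such that, almost surely,
\begin{itemize}
\item[(a)] for $i=1,2$, if $\omega,\omega^i\in\Omega_0$ then $\|\pi_i(Y-Y^i)(t)\|\le C_0|Y-Y^i|_t$ for all $t\le T$;
\item[(b)] if $\omega^1,\omega^2\in\Omega_0$ and $|Y^1-Y^2|_T\le\delta$ then $\omega\in\Omega_*$.
\end{itemize}
Put $q=18C_0^2Ta$. Then, for all $f_i=f_i(\omega_i)$ with $|f_i|\le1$,
$$\ee_*\big|{\rm Cov}_*(f_1,f_2\,|\,\omega_0,Y)\big|\le\frac{12}{\pp(\Omega_*)}\big(\pp(\Omega_*\setminus\Omega_0)+a+\sqrt q+q\big).$$
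\end{lemma}

Multiplying $Y$ by a deterministic positive weight leaves $\sigma(Y)$ unchanged, but it can make $a$ arbitrarily small. To exploit this for a field $u$, we ask that the difference of two solutions with locally equal noises obeys an interior estimate like a caloric function.

\begin{defi}\rm\label{stable}
An adapted random distribution $u$ on $\cQ$ is \emph{causally stable} if there is $r\in\NN$ with the following property. For all $\rho\in(0,1/10)$ and $N\in\NN$ there is a finite random variable $c$ such that, for each $z=(s,x)$ with $s\ge4\rho$, we have $[u]_{r,B_T(z,\rho)}\le c\langle x\rangle^r$ a.s.\ and
\begin{equation}\label{cs}
[u-u']_{r,B_t(z,\rho)}\le(c+c')\,\langle x\rangle\,[u-u']_{N,B_t(z,2\rho)}\quad\mbox{for all $t\le T$, a.s.,}
\end{equation}
whenever the noises of the inputs $\omega$ and $\omega'$ agree on $B_T(z,3\rho)$.
\end{defi}

\begin{theo}\label{criterion}
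If $u$ is causally stable then $(u,\xi)$ is a Markov field.
\end{theo}

\begin{rem}\rm
\begin{itemize}
\item[(i)] In (\ref{cs}) the norm on the right is arbitrarily weak, and both sides end at the same time $t$. Adaptedness is what fails for the time-periodic solutions of \cite{NP94}.
\item[(ii)] Conditional independence for two coupled equations is related to the factorisation of a Jacobian in \cite{AFN95}. Approximation in total variation is used for finite systems of stochastic differential equations in \cite{BM26}. Our proof of Lemma \ref{split} combines the reference measure of filtering theory \cite{KS68} with a random codebook. The weights in the proof of Theorem \ref{criterion} are modelled on those of \cite{HL18}.
\end{itemize}
\end{rem}

The simplest application extends the positive result of \cite{NP94} to noises with jumps, in any dimension.

\begin{cor}\label{levy}
Let $f$ be Lipschitz and let $u$ be an adapted weak solution of $\cL u=f(u)+\xi$ in $\cQ$. Assume that $\|u\|_{L^1(B(z,1)\cap\cQ)}\le c\langle x\rangle^r$ for all $z=(s,x)$, with some $r$ and a finite random variable $c$. Then $u$ is a Markov field.
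\end{cor}

We turn to singular equations. Fix a regularity structure with sectors ${\cal V}$ and $\bar{\cal V}$, the latter being in the domain of $\cI$ and closed under multiplication by polynomials. Fix $\gamma,\bar\gamma>0$ such that $\gamma$ is not a degree and $\gamma<\bar\gamma+2\notin\NN$. For $W$ in $\cD^\gamma$ and $G$ in $\cD^{\bar\gamma}$, with values in ${\cal V}$ and $\bar{\cal V}$, we write $\cL W=G$ if
$$W-Q_\gamma\cI G\ \mbox{ is polynomial valued}\qquad\mbox{and}\qquad\cL\cR W=\cR G .$$
This relation is local, and it holds at positive times for the solutions of the fixed point problems in \cite{Hai14}. The analytic step is the following deterministic estimate.

\begin{prop}\label{interior}
Let $\rho<1/10$, $N\in\NN$, $b\ge0$, and let $K$ be supported in $B(0,\rho/4)$. Let $\Lambda\ge1$ bound the model on $B(z,3)$. Let $W,G$ have finite norms on $B_t(z,2\rho)$ and satisfy $\cL W=G$ there. Assume that
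$$\|G\|_{\bar\gamma,O}\le\Lambda(\|W\|_{\gamma,O}+b),\qquad|G(y)|_\beta\le\Lambda\Big(\sum_{\alpha<\beta+2}|W(y)|_\alpha+b\Big)$$
for all $O=B_t(z,\sigma)$ with $\rho\le\sigma\le2\rho$, all $y\in O$ and all $\beta$. Then
$$\|W\|_{\gamma,B_t(z,\rho)}\le C\Lambda^p\big([\cR W]_{N,B_t(z,2\rho)}+b\big),$$
where $C,p$ depend only on the structure and on $\gamma,\bar\gamma,K,\rho,N$.
\end{prop}

Call a map $F:Q_\gamma{\cal V}\to Q_{\bar\gamma}\bar{\cal V}$ \emph{subcritical} if for each $R$ there is $L_R$ such that
\begin{equation}\label{sub}
\begin{split}
\|F(U)-F(U')\|_{\bar\gamma,O}&\le L_R\|U-U'\|_{\gamma,O},\\
|F(\tau)-F(\tau')|_\beta&\le L_R\sum_{\alpha<\beta+2}|\tau-\tau'|_\alpha ,
\end{split}
\end{equation}
whenever $O$ is a box and the model, $U,U',\tau,\tau'$ have norms at most $R$.

\begin{defi}\rm\label{loc}
A random distribution $u$ on $(0,\zeta)\times M$, with random lifetime $\zeta$, is a \emph{localisable solution} if for each $\rho\in(0,1/10)$ there are a truncation $K$ supported in $B(0,\rho/4)$, a subcritical $F$, a random model $Z$ and a random $U$, locally in $\cD^\gamma$, with the following properties.
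\begin{itemize}
\item[(i)] $\cL U=F(U)$ and $\cR U=u$ on $(0,\zeta)\times M$, and $U$ together with its lifetime is adapted.
\item[(ii)] For $z=(s,x)$ with $s\ge4\rho$, the restriction of $Z$ to $B_T(z,2\rho)$ is a function of the noise in $B_T(z,3\rho)$.
\item[(iii)] If $M=\NT^d$ then $\|U\|_{\gamma,(2\rho,\zeta)\times M}=\infty$ on $\{2\rho<\zeta\le T\}$. If $M=\NR^d$ then $\zeta=\infty$, the constant $L_R$ grows polynomially, and every moment of $\|U\|_{\gamma,B_T(z,2\rho)}$ and of the norm of $Z$ on $B(z,3)$ is bounded uniformly over $4\rho\le s\le T+1$ and $x\in\NR^d$.
\end{itemize}
\end{defi}

\begin{theo}\label{main}
Let $u$ be a localisable solution with $\pp(\zeta>T)>0$. Then $(u,\xi)$ is a Markov field under $\pp(\,\cdot\,|\,\zeta>T)$.
\end{theo}

A renormalised solution is usually constructed from one fixed truncation, and its model then has a fixed positive range of dependence. We have to show that this range can be shrunk without changing the solution. Consider on $\NT^d$ a system
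\begin{equation}\label{spde}
\cL u=f(u,\nabla u)+g(u)\,\xi
\end{equation}
with smooth coefficients and Gaussian white noise. Assume that it is subcritical in the sense of \cite{BHZ19}, with the same regularity assigned to all components. Let $Z_\eps^{K,\sg}$ be the lift of the mollified noise for the truncation $K$, renormalised by an element $\sg$ of the group of \cite{BHZ19}. The counterterms of the corresponding equation depend on $\sg$ but not on $K$ \cite{BCCH21}. We call (\ref{spde}) \emph{standard} if the usual solution theory applies, in the following sense.
\begin{itemize}
\item[(T1)] Every tree other than a noise has degree greater than $-(d+2)/2$. The BPHZ lifts then converge in probability for any choice of kernels, by \cite{CH16} or \cite[Thm.\ 2.33]{HS24}.
\item[(T2)] The Cauchy theory of \cite[Sections 7, 9]{Hai14} holds in some H\"older space $C^\eta$. That is, for any $K$, if $Z_\eps^{K,\sg_\eps}$ converges in probability, then the solutions of the renormalised equations with initial datum $u_0\in C^\eta$ converge to $\cR U$ up to its lifetime. Here $U$ is the maximal solution for the limiting model. Its lifetime is the time at which the $C^\eta$-norm of $\cR U$, and with it the norm of $U$, becomes unbounded.
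\end{itemize}
Examples are the generalised KPZ systems
$$\cL u=f_2(u)(\partial_xu,\partial_xu)+f_1(u)\partial_xu+f_0(u)+g(u)\xi$$
on $\NT$ \cite{BGHZ22}, the Yang--Mills Langevin dynamic with DeTurck term on $\NT^2$ \cite{CCHS22}, and (\ref{phi4}) on $\NT^3$ \cite{Hai14}.

\begin{prop}\label{bphz}
The BPHZ solution of a standard system, with any initial datum in $C^\eta$ independent of the noise, is a localisable solution. Hence Theorem \ref{main} applies to it.
\end{prop}

Finally we consider (\ref{phi4}) with any $\mu\in\NR$. We use two known results. First, periodic solutions $u^n$ of period $n$ are global, and Moinat and Weber's bound \cite{MW20} gives, for all $p<\infty$ and $t_1>0$,
\begin{equation}\label{mw}
\sup_n\sup_z\ \ee\,\|u^n-K*\xi^n\|^p_{L^\infty(B(z,1)\cap\{t>t_1\})}<\infty ,
\end{equation}
where $\xi^n$ is the periodised noise. Second, by \cite[Thm.\ 1.1]{DHYZ25}, for initial data in a weighted space $C^{-1/2-\kappa}$ the $u^n$ converge in probability to the unique solution $u$ on $\NR^3$, and this dynamic has an invariant measure. Below, the initial datum is any random element of this space, or of $C^{-1/2-\kappa}(\NT^3)$, which is independent of the noise.

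\begin{prop}\label{cube}
Let $u$ be the solution of (\ref{phi4}) on $\NT^3$ or $\NR^3$.
\begin{itemize}
\item[(i)] $u$ is a localisable solution with $\zeta=\infty$.
\item[(ii)] Let $u_\eps=\psi_\eps*u$, where $\psi_\eps$ is the parabolic rescaling of an even, compactly supported mollifier. There are constants $c_\eps$ such that $\cL u+u_\eps^3-c_\eps u_\eps\to\xi$ in probability, as distributions on $\cQ$.
\end{itemize}
\end{prop}

Part (ii) is a space-time counterpart of the renormalised cube in \cite[Section 6]{GH21}. It allows us to drop the noise from the $\sigma$-algebras.

\begin{theo}\label{phi4theo}
The solution $u$ of the dynamical $\Phi^4_3$ model on $\NT^3$ or $\NR^3$ is a Markov field.
\end{theo}

\begin{cor}\label{spatial}
\begin{itemize}
\item[(i)] On $\NR^3$, let $t_0\in(0,T)$ and $D_a=\{(t,x)\in\cQ:t>t_0,\ x_1>a\}$, and consider the spatial filtration $\cG_a=germ^u(\cQ\setminus D_a)$, $a\in\NR$. Then
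$$\ee[\Phi\,|\,\cG_a]=\ee[\Phi\,|\,germ^u(\partial D_a)]$$
for every bounded $\cF^u(D_a)$-measurable $\Phi$.
\item[(ii)] Let $u$ be a stationary solution on $\NR\times\NR^3$ and let $D$ be bounded and open. Then $\cF^u(D)$ and $\cF^u(\NR^4\setminus\overline D)$ are conditionally independent given $germ^u(\partial D)$.
\end{itemize}
\end{cor}

\section{Proofs}\label{proofs}
{\it Proof of} {\bf Lemma \ref{split}}.
Build $\omega^{i,k}$, $k\ge1$, like $\omega^i$ from sequences of independent copies. Let ${\cal S}_i$ be generated by $\omega_i$ and by the copies of $\omega_{3-i}$. Then $\sigma(\omega_0),{\cal S}_1,{\cal S}_2$ are independent. Given $(\omega_0,\omega_i)$, the pairs $(\ind_{\Omega_0}(\omega),Y)$ and $(\ind_{\Omega_0}(\omega^{i,k}),Y^{i,k})$, $k\ge1$, are i.i.d.\ in a separable metric space. The first is therefore a.s.\ a limit point of the others, so that
\begin{equation}\label{dense}
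\inf\{|Y-Y^{i,k}|_T:\omega^{i,k}\in\Omega_0\}=0\quad\mbox{a.s.\ on }\{\omega\in\Omega_0\}.
\end{equation}

Let ${\mathscr W}$ be an independent cylindrical Wiener process on $H$. Put $\theta=\sqrt a$, take $0<\eps\le\delta/(4\theta)$, and define the observation
$$\Theta(t)=\eps^{-1}\int_0^tY(s)\,\dd s+{\mathscr W}(t).$$
We work in the filtration of ${\mathscr W}$, with all inputs and copies known at time zero. The seminorms $|\cdot|_t$ make sense for $\dot{\mathscr W}$ and $\dot\Theta$ through stochastic integrals. Since $\ee|\dot{\mathscr W}|_T^2\le a^2$, we have $\pp(|\dot{\mathscr W}|_T>\theta)\le a$.

Let $k_i(t)$ be the least $k$ such that
$$\omega^{i,k}\in\Omega_0\qquad\mbox{and}\qquad|\eps^{-1}Y^{i,k}-\dot\Theta|_t\le2\theta .$$
Put $b_i(t)=\eps^{-1}\pi_iY^{i,k_i(t)}(t)$, and $b_i(t)=0$ if there is no such $k$. Let $E_i$ be the event that $k_i(T)$ exists. The process $b_i$ is bounded and predictable, and both $b_i$ and $E_i$ are determined by $\omega_0,{\cal S}_i,\Theta$. On $E_1\cap E_2$ the two transcripts selected at time $T$ are within $4\theta\eps\le\delta$ of each other. So $E_1\cap E_2\subseteq\Omega_*$ by (b).

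Write $\cE(b)=\exp(\int_0^T\langle b,\dd\Theta\rangle-\frac12\int_0^T\|b\|^2\dd t)$ and $\mathbb{Q}=\cE(Y/\eps)^{-1}\pp$. By the Cameron--Martin theorem, under $\mathbb{Q}$ the process $\Theta$ is a cylindrical Wiener process independent of $\omega_0,{\cal S}_1,{\cal S}_2$, whose joint law is unchanged. The finite measure
$$\tilde\pp=\ind_{E_1}\cE(b_1)\cdot\ind_{E_2}\cE(b_2)\cdot\mathbb{Q}$$
has a density of product form. Under it, ${\cal S}_1$ and ${\cal S}_2$ are therefore conditionally independent given $\cG=\sigma(\omega_0,\Theta)$. Since $b_1\perp b_2$,
$$\Psi:=\frac{\dd\tilde\pp}{\dd\pp}=\ind_{E_1\cap E_2}\,e^{I_T-\langle I\rangle_T/2},\qquad I_t=\int_0^t\langle b_1+b_2-Y/\eps,\dd{\mathscr W}\rangle .$$
Thus $\Psi$ vanishes off $\Omega_*$, and $\ee_*\Psi\le1$ by the supermartingale property.

On the event $\{\omega\in\Omega_0,\ |\dot{\mathscr W}|_T\le\theta\}$, both $E_i$ occur by (\ref{dense}), and $|Y-Y^{i,k_i(t)}|_t\le3\theta\eps$. By (a), $\langle I\rangle_T\le q$ there. Stopping $I$ when its bracket exceeds $q$ and using $(1-e^x)^+\le|x|$, we obtain
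\begin{equation}\label{tv}
\ee_*|1-\Psi|\le2\,\ee_*(1-\Psi)^+\le\frac{2}{\pp(\Omega_*)}\big(\pp(\Omega_*\setminus\Omega_0)+a+\sqrt q+q\big).
\end{equation}

For $|f|\le1$ let $\tilde f=\ee_*[f\Psi|\cG]/\ee_*[\Psi|\cG]$, with $0/0=0$. Then $\widetilde{f_1f_2}=\tilde f_1\tilde f_2$ and
$$\ee_*[f|\cG]-\tilde f=\ee_*[(f-\tilde f)(1-\Psi)\,|\,\cG].$$
Applying this to $f_1$, $f_2$ and $f_1f_2$ gives $\ee_*|{\rm Cov}_*(f_1,f_2|\cG)|\le6\,\ee_*|1-\Psi|$.

The bound (\ref{tv}) does not depend on $\eps$, so it remains to let $\eps\to0$. For bounded $f=f(\omega)$ put $g=\ee_*[f|\omega_0,Y]$. Then $\ee_*[f|\cG]=\ee_*[g|\cG]$ because ${\mathscr W}$ is independent of $\omega$. We can approximate $g$ in $L^2$ by bounded functions of $\omega_0$ and finitely many integrals $\int_0^t\langle Y,h\rangle\,\dd s$, continuous in the latter. These integrals are the limits of the $\cG$-measurable variables $\eps\langle\Theta(t),h\rangle$. Hence $\ee_*[g|\cG]\to g$ in $L^2$.\qed

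\noindent{\it Proof of} {\bf Theorem \ref{criterion}}.
For later use we carry along an event $\Omega_*$ on which $u$ is defined and satisfies the bounds of Definition \ref{stable}. In the present theorem $\Omega_*$ is the whole space, so condition (b) of Lemma \ref{split} is void.

\emph{Step 1: the two parties.}
Fix $D\subseteq(t_0,T)\times M$ and $\rho=4^{-j}<(t_0\wedge1)/10$. Take a smooth partition of unity $\chi_z=\chi(\cdot-z)$, indexed by the grid of mesh $\rho$ in $\NR\times M$, with $\chi_z$ supported in $B(z,\rho)$. Let $\GG$ consist of the grid points $z=(s,x)$ with $4\rho\le s<T+\rho$, and write $z\sim z'$ if $|z-z'|\le2\rho$. Put
\begin{gather*}
\GG_1=\{z\in\GG:B(z,\rho)\cap D\ne\emptyset\},\qquad\GG_2=\GG\setminus\GG_1,\\
\Sigma=\{z\in\GG:B(z,3\rho)\cap\partial D\ne\emptyset\},\qquad S=(\partial D)^{4\rho}.
\end{gather*}
Split the input into
$$\omega_0=\xi|_S,\qquad\omega_1=\xi|_{D\setminus S},\qquad\omega_2=(\iota,\xi|_{\cQ\setminus(D\cup S)}).$$
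A box which meets both $D$ and $\cQ\setminus D$ meets $\partial D$. This gives the first two of the following facts. The third follows from adaptedness and $\rho<t_0/10$.
\begin{itemize}
\item[(G1)] For $z\in\GG_i$, the noises of $\omega$ and $\omega^i$ agree on $B_T(z,3\rho)$.
\item[(G2)] If $z\in\GG_1$, $z'\in\GG_2$ and $z\sim z'$, then $z,z'\in\Sigma$.
\item[(G3)] Grid points with $s<4\rho$ have no neighbour in $\GG_1$, and $u=u^2$ on their boxes.
\end{itemize}

\emph{Step 2: coordinates.}
Let $m=r+d+2$, $n=d+2$ and $N=2(m+n)$. For $z\in\GG$ and $t\in[0,T]$ define $y_z(t)\in H^{-m}(\NT^d)$ by
$$\langle y_z(t),\varphi\rangle=u\Big((s',x')\mapsto\chi_z(s',x')\,\frac{(t-s')_+^{m-1}}{(m-1)!}\,\varphi(x')\Big),$$
where $\varphi$ is read as a periodic function on $M$. The test function is a $C^r$-limit of elements of $C_c^\infty(B_t(z,\rho))$, and it is Lipschitz in $t$ with values in $C^r$. Hence $y_z$ is continuous and
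\begin{equation}\label{up}
\|y_z(t)\|\le C[u]_{r,B_t(z,\rho)},
\end{equation}
and the same holds for differences. Moreover $\partial_t^my_z$ is the periodisation of $\chi_zu$, so $y_z$ and $\chi_zu$ generate the same $\sigma$-algebra.

Let $J(s)=\frac{s^{n-1}}{(n-1)!}(1-\Delta)^{-n/2}$, and let $J*y$ denote convolution in time over $[0,t]$. We insert the partition of unity, integrate by parts $m+n$ times in time, and use (G3). For $z\in\GG_i$ this gives
\begin{equation}\label{down}
[u-u^i]^2_{N,B_t(z,2\rho)}\le C\sum_{z'\in\GG,\,z'\sim z}\int_0^t\|J*(y_{z'}-y_{z'}^i)(s)\|^2\,\dd s .
\end{equation}

\emph{Step 3: weights.}
For $\lambda\ge1$ and $z\in\GG$ with space coordinate $x$, set
$$e_z(t)=e^{-\lambda t-(1+t)\langle x\rangle},\qquad\sA_z(t)=\langle x\rangle\,e^{-(\lambda+\langle x\rangle)t}J(t).$$
Then $\langle x\rangle e_z\,(J*y)=\sA_z*(e_zy)$. Since $n>d/2$, the operator $(1-\Delta)^{-n/2}$ is Hilbert--Schmidt, and
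$$a^2:=T\sum_{z\in\GG}\int_0^T\|\sA_z(t)\|_{HS}^2\,\dd t\le C\sum_{z\in\GG}\frac{\langle x\rangle^2}{(\lambda+\langle x\rangle)^{2d+3}}\longrightarrow0\qquad(\lambda\to\infty).$$
Take $\lambda$ so large that $a\le1$. We define $|\cdot|_t$ by $\sA_z$ on the $z$-th coordinate, so that $|y|_t^2\le\int_0^t\|y(s)\|^2\dd s$.

Let $c$ belong to $\rho$ and $N$, and put $\Omega_0=\Omega_*\cap\{c\le R\}$. The constants in this step may depend on $R$ but not on $\lambda$. For neighbours $z\sim z'$ and $s\le t$ we have $\langle x\rangle e_z(t)\le C\langle x'\rangle e_{z'}(s)$. If $\omega,\omega^i\in\Omega_0$, then (G1), (\ref{up}), (\ref{cs}) and (\ref{down}) therefore give
\begin{equation}\label{lattice}
\|e_z(t)(y_z-y_z^i)(t)\|^2\le C\sum_{z'\in\GG,\,z'\sim z}|e_{z'}(y_{z'}-y_{z'}^i)|_t^2,\qquad z\in\GG_i .
\end{equation}

Define the transcript on $\Omega_*$ by $Y=(e_zy_z)_{z\in\Sigma}$, and let $H_i$ consist of the coordinates in $\Sigma\cap\GG_i$. By the growth bound in Definition \ref{stable}, $Y$ is continuous, it is bounded on $\Omega_0$, and
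$$\phi_i(t):=\sum_{z\in\GG_i}\|e_z(t)(y_z-y^i_z)(t)\|^2$$
is bounded in $t$. Summing (\ref{lattice}) and using (G2) yields $\phi_i(t)\le C\int_0^t\phi_i(s)\,\dd s+C|Y-Y^i|_t^2$. By Gronwall's lemma,
\begin{equation}\label{gron}
\phi_i(t)\le C_0^2\,|Y-Y^i|_t^2\qquad\mbox{if }\omega,\omega^i\in\Omega_0,
\end{equation}
with $C_0$ independent of $\lambda$. In particular condition (a) holds.

\emph{Step 4: conclusion.}
The $\sigma$-algebra ${\cal H}_\rho=\sigma(\omega_0,Y)$ depends neither on $\lambda$ nor on $R$. We apply Lemma \ref{split} and let first $\lambda\to\infty$ and then $R\to\infty$. It follows that
$${\cal A}_1={\cal H}_\rho\vee\sigma(\omega_1)\qquad\mbox{and}\qquad{\cal A}_2={\cal H}_\rho\vee\sigma(\omega_2)$$
are conditionally independent given ${\cal H}_\rho$ under $\pp_*$.

Next, $y_z$ is ${\cal A}_i$-measurable for $z\in\GG_i$. Indeed, let $k_l$ be the first $k$ with $\omega^{i,k}\in\Omega_0$ and $|Y-Y^{i,k}|_T<1/l$. By (\ref{dense}) and (\ref{gron}), $y_z=\lim_ly_z^{i,k_l}$ a.s.\ on $\Omega_0$. The right-hand side is a function of $\omega_0,\omega_i,Y$ and the independent copies. We freeze the copies by Fubini's theorem and let $R\to\infty$. Also, $u$ before time $t_0$ is ${\cal A}_2$-measurable by adaptedness.

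If $z\in\GG$ and $B(z,\rho)$ meets $D^\rho$, then $z\in\GG_1\cup\Sigma$. If it meets $(\cQ\setminus D)^\rho$, then $z\in\GG_2\cup\Sigma$. If it meets $(\partial D)^\rho$, then $z\in\Sigma$. Finally, $B_T(z,\rho)\subseteq S$ for $z\in\Sigma$. Consequently
$$germ(D)\subseteq{\cal A}_1,\quad germ(\cQ\setminus D)\subseteq{\cal A}_2,\quad\cF((\partial D)^\rho)\subseteq{\cal H}_\rho\subseteq\cF((\partial D)^{4\rho}).$$
Along $\rho=4^{-j}$ the ${\cal H}_\rho$ decrease to $germ(\partial D)$. Reverse martingale convergence finishes the proof.\qed

The next two proofs use a classical absorption argument, cf.\ \cite[Ch.\ V]{Gia83}. Let $a$ be a bounded function such that
\begin{equation}\label{absorb}
a(\sigma)\le\tfrac12a(\sigma+\delta)+\delta^{-p}E\qquad\mbox{for }\rho\le\sigma<\sigma+\delta\le\tfrac32\rho,\quad\delta\le\delta_0 .
\end{equation}
Iterating with $\delta_j=(\delta_0\wedge\frac\rho4)j^{-2}$, $j\ge1$, gives $a(\rho)\le CE$ with $C=C(\rho,p,\delta_0)$.

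\bigskip\noindent{\it Proof of} {\bf Corollary \ref{levy}}.
If the noises agree on $B_T(z,3\rho)$, then $w=u-u'$ satisfies $|\cL w|\le C|w|$ there. Use (\ref{param}) with a truncation rescaled to have support in $B(0,\delta)$; its $L^1$-norm is at most $C\delta^2$. For $a(\sigma)=\|w\|_{L^1(B_t(z,\sigma))}$ we get
$$a(\sigma)\le C\delta^2a(\sigma+\delta)+C\delta^{-p}[w]_{N,B_t(z,2\rho)}.$$
This is (\ref{absorb}) for small $\delta_0$, so $u$ is causally stable. Since $\xi=\cL u-f(u)$, we have $\cF(O)=\cF^u(O)$ for all open $O$.\qed

\noindent{\it Proof of} {\bf Proposition \ref{interior}}.
Put $w=\cR W$, $E=[w]_{N,B_t(z,2\rho)}+b$ and $a(\sigma)=\|W\|_{\gamma,B_t(z,\sigma)}$. Fix $\rho\le\sigma<\sigma+\delta\le3\rho/2$ and write $a^+=a(\sigma+\delta)$. The letter $P$ stands for any bound of the form $C(\Lambda/\delta)^p$, and $q$ for a large exponent; both may change from line to line. Let $\nu>0$ be the smallest gap in the finite set consisting of $\gamma$, $\bar\gamma+2$, the degrees, and the degrees increased by two.

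\emph{Step 1: the values of $W$.}
Write $W=\sum_{|k|<\gamma}W_k{\bf X}^k+Q_\gamma\cI G$, where $|k|$ is the parabolic degree. Choose test functions $\varphi_k$, supported in $B_0(0,1)$, which are dual to the monomials of degree below $\gamma$. For $y\in B_t(z,\sigma)$ and $\ell\le\delta$, the rescaled function $\varphi^\ell_{k,y}$ is supported in $B_t(z,\sigma+\delta)$, and
$$\Pi_yW(y)(\varphi^\ell_{k,y})=\ell^{|k|}W_k(y)+\Pi_y(Q_\gamma\cI G(y))(\varphi^\ell_{k,y}).$$
Put $n(y)=\sum_\alpha\ell^\alpha|W(y)|_\alpha$. By (R) and the pointwise assumption on $G$,
\begin{align*}
n(y)&\le C\ell^{-q}E+P\ell^\gamma a^++C\Lambda\sum_\beta\ell^{\beta+2}|G(y)|_\beta\\
&\le P\ell^{-q}E+P\ell^\gamma a^++C\Lambda^2\ell^\nu n(y).
\end{align*}
For $\ell\le1/P$ the last term can be absorbed. Dividing by $\ell^\alpha$ for each degree $\alpha<\gamma$, we get
\begin{equation}\label{values}
\sup_{B_t(z,\sigma)}|W|\le P(\ell^\nu a^++\ell^{-q}E).
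\end{equation}

\emph{Step 2: the increments of $W$.}
Let $\chi$ be a cut-off which equals one on $B(z,\sigma+\delta/3)$, vanishes outside $B(z,\sigma+2\delta/3)$, and has derivatives bounded by powers of $1/\delta$. The product $\chi G$ of its Taylor lift with $G$, extended by zero, has $\cD^{\bar\gamma}$-norm at most $P(a^++b)$ on $(-\infty,t)\times M$.

By (\ref{param}), on $B_t(z,\sigma)$ we have
$$h:=w-K*(\chi\cR G)=K*((1-\chi)\cL w)-\tilde K*w .$$
For $y$ in this box, $h(y)$ is thus the value of $w$ on the test function
$$\cL^*[(1-\chi)K(y-\cdot)]-\tilde K(y-\cdot).$$
This function is smooth, because $1-\chi$ vanishes within distance $\delta/3$ of $y$. It is supported in $B_t(z,2\rho)$, because $K$ is non-anticipative and has range below $\rho/4$. Hence $h$ and its derivatives up to any fixed order are bounded by $PE$.

Let $\tilde W$ be the sum of ${\cal K}(\chi G)$ and the Taylor lift of $h$. By (S),
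$$\|\tilde W\|_{\bar\gamma+2,B_t(z,\sigma)}\le P(a^++E).$$
The difference $W-Q_\gamma\tilde W$ is a polynomial valued element of $\cD^\gamma$ with zero reconstruction, so it vanishes. All degrees removed by $Q_\gamma$ are at least $\gamma+\nu$. Therefore, for $y,y'\in B_t(z,\sigma)$ and $\alpha<\gamma$,
\begin{equation}\label{incr}
|W(y)-\Gamma_{yy'}W(y')|_\alpha\le P(a^++E)\,\|y-y'\|^{\gamma-\alpha+\nu}.
\end{equation}

\emph{Step 3: absorption.}
Use (\ref{incr}) for pairs with $\|y-y'\|\le\ell'$, and (\ref{values}) for the other pairs. This gives
$$a(\sigma)\le P\ell'^{\,\nu}(a^++E)+P\ell'^{-q}(\ell^\nu a^++\ell^{-q}E).$$
Choosing first $\ell'$ and then $\ell$ of the form $1/P$, we reach $a(\sigma)\le\frac12a^++C(\Lambda/\delta)^pE$. Now apply (\ref{absorb}).\qed

\noindent{\it Proof of} {\bf Theorem \ref{main}}.
Let $\Omega_*=\{\zeta>T\}$, and fix $\rho$ and $N$. Suppose that the noises of two inputs agree on $B_T(z,3\rho)$ and that both solutions live beyond $t\le T$. By Definition \ref{loc}(ii) and (R), $U$ and $U'$ solve the same equation on $B_t(z,2\rho)$ with respect to either of the two models. By (\ref{sub}), Proposition \ref{interior} applies to $W=U-U'$, $G=F(U)-F(U')$ and $b=0$. Hence
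\begin{equation}\label{strong}
\|U-U'\|_{\gamma,B_t(z,\rho)}\le C(R+L_R)^p\,[u-u']_{N,B_t(z,2\rho)},
\end{equation}
where $R\ge1$ bounds $U$ and $U'$ on $B_t(z,2\rho)$ and one of the two models on $B(z,3)$.

Together with (R) this gives the bounds of Definition \ref{stable} on $\Omega_*$. On $\NR^d$, the moment assumption and the Borel--Cantelli lemma show that the local norms grow more slowly than any power of $\langle x\rangle$. So a finite $c$ exists, and Theorem \ref{criterion} applies. On $\NT^d$, we take for $c$ a sufficiently large increasing function of $\|U\|_{\gamma,(2\rho,T)\times M}$ and of the norm of $Z$ on $(-3,T+4)\times M$, which dominates both. Then the proof of Theorem \ref{criterion} applies once condition (b) of Lemma \ref{split} is checked. We do this now, in the notation of that proof, with $R$ and $\lambda$ fixed.

Let $\omega^1,\omega^2\in\Omega_0$ and $|Y^1-Y^2|_T\le\delta$, and suppose that $\zeta=\zeta(\omega)\le T$. By adaptedness, $\zeta\ge t_0$ and $U=U^2$ before $t_0$. For $5\rho\le t<\zeta$, let $\mathfrak n(t)$ be the norm of $U$ on $(2\rho,t)\times M$ computed only with pairs $|y-y'|<\rho/2$. Then $\mathfrak n(5\rho)\le R$. The function $\mathfrak n$ is continuous: $U$ and $\Gamma$ are continuous, and by the argument for (\ref{incr}) the quotients in the norm tend to zero at the diagonal, locally uniformly.

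Suppose that $\mathfrak n(t)\le R+2$. For $z\in\GG_i$ we have $Z=Z^i$ on $B_T(z,2\rho)$, so $\|U\|_{\gamma,B_t(z,2\rho)}$ is bounded by a deterministic constant. Therefore (\ref{strong}) and (\ref{lattice}) hold for the pair $\omega,\omega^i$ up to time $t$, with deterministic constants. Put $v_z=e_z(y_z-y_z^i)$ for $z\in\GG_i$, $i=1,2$. If $z\in\GG_i$ has a neighbour $z'\in\GG_{3-i}$, then (G2) gives
$$e_{z'}(y_{z'}-y^i_{z'})=v_{z'}\pm(Y^1-Y^2)_{z'} .$$
Summing (\ref{lattice}) over $\GG$ yields $\|v(s)\|^2\le C\int_0^s\|v\|^2+C\delta^2$ for $s\le t$, so $\|v\|\le C\delta$ on $[0,t]$. The grid $\GG$ is finite, so the weights are bounded below. By (\ref{down}) and (\ref{strong}),
$$\|U-U^i\|_{\gamma,B_t(z,\rho)}\le C\delta,\qquad z\in\GG_i .$$
Each pair entering $\mathfrak n(t)$ lies in one of these boxes or before time $5\rho$. Hence $\mathfrak n(t)\le R+C\delta\le R+1$ for a small deterministic $\delta$.

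By continuity, $\mathfrak n\le R+1$ on $[5\rho,\zeta)$. As the model has finite norm, this contradicts Definition \ref{loc}(iii). So $\omega\in\Omega_*$, which is (b).\qed

\noindent{\it Proof of} {\bf Proposition \ref{bphz}}.
Let $F$ be the lift of the right-hand side of (\ref{spde}). If $\mathfrak r$ is the regularity assigned to $u$, subcriticality says that each term has degree greater than $\mathfrak r-2$ when $u$ and $\nabla u$ are given the degrees $\mathfrak r\wedge0$ and $\mathfrak r-1$. Replacing one occurrence of $u$ by a symbol of degree $\alpha$ thus produces only degrees $\beta>\alpha-2$. This gives the second inequality in (\ref{sub}). By the rules for products and compositions \cite[Section 4]{Hai14}, it also gives the first one with some $\bar\gamma>\gamma-2$.

Let $K$ be the truncation which defines $u$, and let $K'$ be any other. Let $\sg_\eps$ and $\sg'_\eps$ be their BPHZ characters. We claim that $Z_\eps^{K',\sg_\eps}$ converges in probability; compare \cite[Rem.\ 4.4]{Hai18}.

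Enlarge the structure by allowing any kernel edge to be replaced by an edge of a new type. The old edges carry $K'$ and the new ones carry $K-K'$, which is smooth and vanishes near the origin. Give the new type so large a degree that every tree containing it has positive degree. The enlarged structure is subcritical and satisfies (T1). It has the same trees of negative degree as before, so its BPHZ character is $\sg'_\eps$.

Let $\boldsymbol\Pi_\eps$ be the uncentred realisation of trees underlying $Z_\eps^{K,\sg'_\eps}$. Expanding $K=K'+(K-K')$ on every edge writes $\boldsymbol\Pi_\eps\tau$ as a finite sum of BPHZ-renormalised trees of the enlarged structure. It therefore converges in probability as a distribution, and with all moments because it lies in finitely many Wiener chaoses. By stationarity, $\ee\,\boldsymbol\Pi_\eps\tau$ is a polynomial of bounded degree. So $\ee\,\boldsymbol\Pi_\eps\tau(0)$ converges for every $\tau$.

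By \cite[Section 6.3]{BHZ19} there is a unique group element $\mathsf h_\eps$ whose action on $\boldsymbol\Pi_\eps$ makes these expectations vanish on all trees of negative degree, and $\mathsf h_\eps$ is a polynomial in the expectations. Thus $\mathsf h_\eps$ converges. By uniqueness, renormalising by $\sg_\eps$ is the same as renormalising by $\sg'_\eps$ and then by $\mathsf h_\eps$. So $Z_\eps^{K',\sg_\eps}$ is the image of the convergent models $Z_\eps^{K',\sg'_\eps}$ under the convergent $\mathsf h_\eps$. The action is jointly continuous \cite[Section 6.2]{BHZ19}, and the claim follows.

The models $Z_\eps^{K,\sg_\eps}$ and $Z_\eps^{K',\sg_\eps}$ lead to the same renormalised equation. By (T2), the two limiting solutions agree while both exist, and then their lifetimes agree as well. This gives (i) and (iii) of Definition \ref{loc} for $K'$; adaptedness holds since all kernels are non-anticipative. A tree with $k$ kernel edges involves the noise only in the past, and only within $k$ times the range of $K'$. So (ii) holds when this range is small enough.\qed

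\noindent{\it Proof of} {\bf Proposition \ref{cube}}.
Fix a truncation $K$, its BPHZ model and a small $\kappa>0$. The symbols $\sX=\cI(\Xi)$, $\sV_3=\cI(\sX^3)$ and $\sV_2=\cI(\sX^2)$ have degrees $-\frac12-\kappa$, $\frac12-3\kappa$ and $1-2\kappa$. Put $X=K*\xi$ and $V_k=K*{:}X^k{:}\,$, so that $\Pi_z\sV_k=V_k-V_k(z)$. Take $\gamma=1+3\kappa$ and $\bar\gamma=\kappa$. By \cite[Sections 9.2, 9.4, 10.5]{Hai14}, a periodic solution is the reconstruction of
\begin{equation}\label{ansatz}
U=\sX+W,\qquad W=v\ind-\sV_3-3v\sV_2+v'\cdot{\bf x},
\end{equation}
where $v=u-X$ and ${\bf x}$ denotes the spatial monomials. We have $\cL U=F(U)$ with $F(U)=\Xi+Q_{\bar\gamma}(\mu_KU-U^3)$. A change of truncation only changes the finite constant $\mu_K$. Explicitly,
\begin{equation}\label{u3}
Q_{\bar\gamma}U^3=\sX^3+3\sX^2W+3\sX(v^2\ind-2v\sV_3)+v^3\ind .
\end{equation}

(i) On $\NT^3$ this is Proposition \ref{bphz}. For $\NR^3$, take $K$ with small support. We first bound the periodic solutions. We have $\cL W=G$ for $G=F(U)-\Xi-(\tilde K*\xi)\ind$. We claim that Proposition \ref{interior} applies with $b=1$ and with $\Lambda$ polynomial in the local norm of $Z$ and in $\|v\|_{L^\infty(B_T(z,2\rho))}$.

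All coefficients of $G$ are bounded by such a $\Lambda$, except the coefficient $-3v'$ of $\sX^2{\bf x}$. This symbol has degree $\beta=-2\kappa$, and $v'$ sits in degree $1<\beta+2$. So the pointwise assumption holds.

For the other assumption, the term $\sX^2W$ is linear in $W$. Write $\delta v$ and $\delta V_3$ for the increments from $y'$ to $y$ in a box $O$. By (\ref{ansatz}),
$$|\delta v+\delta V_3|\le\Lambda\|W\|_{\gamma,O}\|y-y'\|^{1-2\kappa},\qquad|\delta V_3|\le\Lambda\|y-y'\|^{1/2-3\kappa}.$$
The $\ind$-component of the increment of $v^2\ind-2v\sV_3$ equals
$$2v(y')(\delta v+\delta V_3)+(\delta v+\delta V_3)(\delta v-\delta V_3)+(\delta V_3)^2 .$$
Its $\sV_3$-component is $-2\delta v$. We bound $\delta v-\delta V_3$ by a supremum, and $|\delta(v^3)|$ by $3\|v\|_\infty^2|\delta v|$. After enlarging $\Lambda$, this gives $\|G\|_{\bar\gamma,O}\le\Lambda(\|W\|_{\gamma,O}+1)$, which proves the claim.

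Since $\cR W=v$, Proposition \ref{interior} and (\ref{mw}) bound all moments of $\|U^n\|_{\gamma,B_T(z,\rho)}$, uniformly in $n$ and away from $t=0$. By covering, the same holds for boxes of any fixed size.

Pass to a subsequence along which $u^n\to u$ almost surely. On a given box the periodic model equals $Z$ for large $n$, and the constants $\mu_K$, which may depend on $n$, converge. By Fatou's lemma, the lower limit of the norms of $U^n$ on this box has uniformly bounded moments. By the Arzel\`a--Ascoli theorem, a further random subsequence converges in $\cD^{\gamma'}$, $1+2\kappa<\gamma'<\gamma$, to some $U\in\cD^\gamma$ whose norm is at most this lower limit. It has the form (\ref{ansatz}) and satisfies $\cL U=F(U)$ and $\cR U=u$.

Two such limits differ by a polynomial valued element with zero reconstruction, so they coincide. Hence the local limits patch together to a field $U$ which is locally a function of $u$ and $Z$, and is therefore adapted. This gives all properties in Definition \ref{loc}.

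(ii) A subscript $\eps$ on a field denotes convolution with $\psi_\eps$. Let $a_\eps=\ee X_\eps^2$, let $H_j={:}X_\eps^j{:}\,$, and let $b_\eps=\ee[H_2V_{2,\eps}]$. The covariance of $X$ is $O(\|z\|^{-1})$ and $K=O(\|z\|^{-3})$, so $b_\eps=O(\log\frac1\eps)$. On the sector spanned by the symbols in (\ref{u3}) define
\begin{align*}
\Pi^\eps_z\sX^j&=H_j,\qquad\Pi_z^\eps(\sX^2{\bf x})=H_2\,\Pi_z{\bf x},\\
\Pi_z^\eps(\sX\sV_3)&=H_1(V_{3,\eps}-V_3(z)),\\
\Pi_z^\eps(\sX^2\sV_2)&=H_2(V_{2,\eps}-V_2(z))-b_\eps,\\
\Pi_z^\eps(\sX^2\sV_3)&=H_2(V_{3,\eps}-V_3(z))-3b_\eps X_\eps .
\end{align*}
Then $(\Pi^\eps,\Gamma)$ is a smooth model with the same $\Gamma$ as $Z$. We show that it converges to $Z$ in probability.

In the formulas above, replace $V_k(z)$ by $V_{k,\eps}(z)$ and $b_\eps X_\eps$ by $b_\eps X$. The result is the BPHZ lift of white noise in which the edges at the root carry the kernel $\psi_\eps*K$. This kernel converges to $K$ in the norm of $(2-\kappa')$-regularising kernels, for every $\kappa'>0$ \cite[Lemma 10.17]{Hai14}. A BPHZ-renormalised tree is multilinear in its kernels, and its moment bounds are proportional to the product of their norms; see \cite[Thm.\ 2.31]{CH16}, and \cite[Section 7.2]{CCHS22} for the same use. So this lift converges to $Z$.

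The differences between $\Pi^\eps_z$ and this lift are the terms $H_j\,d_k(z)$, where $d_k=V_{k,\eps}-V_k$, and $3b_\eps(X-X_\eps)$. With constants bounded in probability, we have locally
$$|H_j(\varphi_z^\ell)|\lesssim(\ell\vee\eps)^{-j/2-\kappa},\qquad|d_k|\lesssim\eps^{2-k/2-\kappa},$$
and $|(X-X_\eps)(\varphi^\ell_z)|\lesssim\eps^\kappa\ell^{-1/2-2\kappa}$. For $(j,k)=(1,3),(2,2),(2,3)$, the product of the first two bounds is at most $\eps^\kappa\ell^{2-(j+k)/2-3\kappa}$. So the differences tend to zero in the model norm.

By continuity of the reconstruction, $\cR^\eps(Q_{\bar\gamma}U^3)\to\cR(Q_{\bar\gamma}U^3)$ in probability. As $\Pi^\eps$ is smooth, the left-hand side is obtained by evaluating $\Pi_z^\eps Q_{\bar\gamma}U^3(z)$ at $z$. It equals
\begin{equation}\label{reps}
H_3+3H_2(v-d_3-3vd_2)+3H_1(v^2-2vd_3)+v^3+9b_\eps(X_\eps+v).
\end{equation}
On the other hand, (R) and the symmetry of $\psi$ give $v_\eps=v-d_3-3vd_2+O(\eps^\gamma)$ locally uniformly, and
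$$u_\eps^3-3a_\eps u_\eps=H_3+3H_2v_\eps+3H_1v_\eps^2+v_\eps^3 .$$
Since $H_j=O(\eps^{-j/2-\kappa})$ and $\gamma=1+3\kappa$, the expression (\ref{reps}) differs from $u_\eps^3-(3a_\eps-9b_\eps)u_\eps$ by a term which tends to zero locally uniformly, in probability. Finally $\xi=\cL u+\cR(Q_{\bar\gamma}U^3)-\mu_Ku$. So (ii) holds with $c_\eps=3a_\eps-9b_\eps+\mu_K$.\qed

\noindent{\it Proof of} {\bf Theorem \ref{phi4theo}}.
By Proposition \ref{cube}(i) and Theorem \ref{main}, $(u,\xi)$ is a Markov field. By Proposition \ref{cube}(ii), $\xi(\varphi)$ is $\cF^u(O)$-measurable for every $\varphi\in C_c^\infty(O)$. Hence $\cF(O)=\cF^u(O)$ for all open $O\subseteq\cQ$.\qed

\noindent{\it Proof of} {\bf Corollary \ref{spatial}}.
Part (i) is Theorem \ref{phi4theo} for $D=D_a$, since $germ^u(\partial D_a)\subseteq\cG_a$. For (ii), apply the theorem on a time window $(-T,T)$ containing $\overline D$, with initial datum $u(-T)$. Then let $T\to\infty$ and use the monotone class theorem.\qed

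\begin{thebibliography}{99}\small
\bibitem{AFN95} A.\ Alabert, M.\ Ferrante, D.\ Nualart. Markov field property of stochastic differential equations. {\it Ann.\ Probab.} 23 (1995), 1262--1288.
\bibitem{AB13} S.\ Assing, J.\ Bichard. On the spatial dynamics of the solution to the stochastic heat equation. {\it Electron.\ J.\ Probab.} 18 (2013), no.\ 70.
\bibitem{BK08} R.\ Balan, D.\ Kim. The stochastic heat equation driven by a Gaussian noise: germ Markov property. {\it Commun.\ Stoch.\ Anal.} 2 (2008), 229--249.
\bibitem{BG25} N.\ Barashkov, T.\,S.\ Gunaratnam. The Markov property for $\varphi^4_3$ on the cylinder. arXiv:2506.21466.
\bibitem{BM26} P.\ Boeken, J.\,M.\ Mooij. Causal graphs, Markov properties and do-calculus for stochastic differential equations. arXiv:2607.12140.
\bibitem{BCCH21} Y.\ Bruned, A.\ Chandra, I.\ Chevyrev, M.\ Hairer. Renormalising SPDEs in regularity structures. {\it J.\ Eur.\ Math.\ Soc.} 23 (2021), 869--947.
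\bibitem{BGHZ22} Y.\ Bruned, F.\ Gabriel, M.\ Hairer, L.\ Zambotti. Geometric stochastic heat equations. {\it J.\ Amer.\ Math.\ Soc.} 35 (2022), 1--80.
\bibitem{BHZ19} Y.\ Bruned, M.\ Hairer, L.\ Zambotti. Algebraic renormalisation of regularity structures. {\it Invent.\ Math.} 215 (2019), 1039--1156.
\bibitem{CCHS22} A.\ Chandra, I.\ Chevyrev, M.\ Hairer, H.\ Shen. Langevin dynamic for the 2D Yang--Mills measure. {\it Publ.\ Math.\ IH\'ES} 136 (2022), 1--147.
\bibitem{CH16} A.\ Chandra, M.\ Hairer. An analytic BPHZ theorem for regularity structures. arXiv:1612.08138.
\bibitem{DMN94} C.\ Donati-Martin, D.\ Nualart. Markov property for elliptic stochastic partial differential equations. {\it Stochastics Stochastics Rep.} 46 (1994), 107--115.
\bibitem{DHYZ25} P.\ Duch, M.\ Hairer, J.\ Yi, W.\ Zhao. Ergodicity of infinite volume $\Phi^4_3$ at high temperature. arXiv:2508.07776.
\bibitem{Gia83} M.\ Giaquinta. {\it Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems.} Princeton University Press, 1983.
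\bibitem{GH21} M.\ Gubinelli, M.\ Hofmanov\'a. A PDE construction of the Euclidean $\Phi^4_3$ quantum field theory. {\it Comm.\ Math.\ Phys.} 384 (2021), 1--75.
\bibitem{Hai14} M.\ Hairer. A theory of regularity structures. {\it Invent.\ Math.} 198 (2014), 269--504.
\bibitem{Hai18} M.\ Hairer. An analyst's take on the BPHZ theorem. arXiv:1704.08634.
\bibitem{HKN24} M.\ Hairer, S.\ Kusuoka, H.\ Nagoji. Singularity of solutions to singular SPDEs. arXiv:2409.10037.
\bibitem{HL18} M.\ Hairer, C.\ Labb\'e. Multiplicative stochastic heat equations on the whole space. {\it J.\ Eur.\ Math.\ Soc.} 20 (2018), 1005--1054.
\bibitem{HS24} M.\ Hairer, R.\ Steele. The BPHZ theorem for regularity structures via the spectral gap inequality. {\it Arch.\ Ration.\ Mech.\ Anal.} 248 (2024); arXiv:2301.10081.
\bibitem{Iwa92} K.\ Iwata. The inverse of a local operator preserves the Markov property. {\it Ann.\ Scuola Norm.\ Sup.\ Pisa Cl.\ Sci.} (4) 19 (1992), 223--253.
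\bibitem{KS68} G.\ Kallianpur, C.\ Striebel. Estimation of stochastic systems: arbitrary system process with additive white noise observation errors. {\it Ann.\ Math.\ Statist.} 39 (1968), 785--801.
\bibitem{Kun79} H.\ K\"unsch. Gaussian Markov random fields. {\it J.\ Fac.\ Sci.\ Univ.\ Tokyo Sect.\ IA Math.} 26 (1979), 53--73.
\bibitem{KN97} E.\ Kushilevitz, N.\ Nisan. {\it Communication Complexity.} Cambridge University Press, 1997.
\bibitem{Kus79} S.\ Kusuoka. Markov fields and local operators. {\it J.\ Fac.\ Sci.\ Univ.\ Tokyo Sect.\ IA Math.} 26 (1979), 199--212.
\bibitem{LRW21} D.\ Lacker, K.\ Ramanan, R.\ Wu. Locally interacting diffusions as Markov random fields on path space. {\it Stochastic Process.\ Appl.} 140 (2021), 81--114.
\bibitem{McK63} H.\,P.\ McKean. Brownian motion with a several-dimensional time. {\it Theory Probab.\ Appl.} 8 (1963), 335--354.
\bibitem{MW20} A.\ Moinat, H.\ Weber. Space-time localisation for the dynamic $\Phi^4_3$ model. {\it Comm.\ Pure Appl.\ Math.} 73 (2020), 2519--2555.
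\bibitem{NP94} D.\ Nualart, E.\ Pardoux. Markov field properties of solutions of white noise driven quasi-linear parabolic PDEs. {\it Stochastics Stochastics Rep.} 48 (1994), 17--44.
\bibitem{Pit71} L.\,D.\ Pitt. A Markov property for Gaussian processes with a multidimensional parameter. {\it Arch.\ Rational Mech.\ Anal.} 43 (1971), 367--391.
\bibitem{Roz82} Yu.\,A.\ Rozanov. {\it Markov Random Fields.} Springer, 1982.
\end{thebibliography}
\end{document}
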